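# The 4-sphere is unrecognizable

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that no algorithm decides whether a triangulated closed 4-manifold is the 4-sphere, either smoothly or topologically. It follows that every closed connected smooth 4-manifold is unrecognizable. The main step is the construction of a smooth 2-sphere in $S^4$ whose knot group has unsolvable word problem. This also shows that the unknotting problem for 2-knots is undecidable. By a related method we prove that the triviality problem for balanced presentations is undecidable, and that there is a two-relator group with unsolvable word problem.

## 1. Introduction

A closed manifold $Y$ is *unrecognizable* up to a given equivalence if no algorithm decides whether a triangulated closed PL manifold is equivalent to $Y$. In dimension four, the classifications up to PL homeomorphism and up to diffeomorphism agree.

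The 3-sphere is recognizable, by Rubinstein and Thompson [Th]. S. P. Novikov proved that $S^n$ is unrecognizable for $n\ge5$ [VKF]. The case $n=4$ has remained open. Its topological version is the first open question in [B+], and its smooth version is Problem 4.53 of [K3].

Markov [Ma] proved that $\#_k(S^2\times S^2)$ is unrecognizable for some $k$. The value of $k$ was lowered to 14 by Shtan'ko [Sh], to 12 by Gordon [Go2], and to 9 in the topological category by Tancer [Ta]. Most recently, Kegel, Li and Ren [KLR] obtained $k=7$ topologically and $k=9$ smoothly. They report that Gordon has obtained $k=8$ in both categories. We prove the case $k=0$.

**Theorem A.** *There are a computable sequence $X_0,X_1,\dots$ of triangulated PL integral homology 4-spheres and a non-recursive set $S\subset\mathbb N$ such that*

1. *if $i\in S$, then $X_i$ is diffeomorphic to the standard $S^4$;*
2. *if $i\notin S$, then $\pi_1(X_i)$ is infinite.*

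*Consequently $S^4$, and every other closed connected smooth 4-manifold, is unrecognizable up to diffeomorphism, up to homeomorphism, and up to homotopy equivalence.*

The unknotting problem for $n$-spheres in $S^{n+2}$ is decidable for $n=1$, by Haken, and undecidable for $n\ge3$, by Nabutovsky and Weinberger [NW]. González-Acuña, Gordon and Simon [GGS] showed that it is undecidable for $n=2$ if some 2-knot group has unsolvable word problem. They left the existence of such a group open.

**Theorem B.** *There is a smooth 2-knot in $S^4$ whose group has unsolvable word problem. Consequently, no algorithm decides whether a locally flat PL 2-sphere in $S^4$ is unknotted.*

We also settle the algebraic problems through which 4-sphere recognition has usually been approached. A presentation is *balanced* if it has as many relators as generators. The triviality problem was previously known to be undecidable for presentations with seven more relators than generators [KLR]. In the balanced case, Bridson [Br] and Lishak [Li] had obtained non-elementary lower bounds on the number of moves needed to trivialize a presentation.

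**Theorem C.** *No algorithm decides whether a presentation with three generators and three relators defines the trivial group. Consequently, no algorithm decides whether a finite 2-dimensional simplicial complex is contractible.*

One-relator groups have solvable word problem, by Magnus. The least known number of relators for a group with unsolvable word problem was 12, due to Borisov in 1969, until it was lowered to 9 in [KLR]. The following bound is therefore sharp.

**Theorem D.** *There is a group with two generators and two relators that contains every finitely presented group. In particular, it has unsolvable word problem.*

### Method

In Markov's construction, each surplus relator contributes a summand $S^2\times S^2$. To reach $S^4$ we pack all the relations of an undecidable presentation into one relator, which is needed anyway to cancel a generator. The factors of this relator commute with coprime powers of a common element, and this allows them to be separated one at a time. For Theorems A and B these commutation relations come from twist-spun knots. For Theorems C and D they come from a Baumslag–Solitar group.

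Several ingredients have precedents.

- González-Acuña and Montesinos [GM] built 2-knots by identifying a meridian with a torsion element of another knot group.
- Kanenobu [Ka] used coprime twist-spins to make one relation imply many.
- Section 2 uses Mihailova's fibre product [Mi] and a variant of Higman's argument for joins of benign subgroups [Hi].
- The first step of Lemma 7.1 adapts an argument of Miller and Schupp [MS].
- The amalgamation in Section 6 is a standard Adian–Rabin device; compare [GGS] and [Br].

Sections 2–6 prove Theorems A and B. Section 7 is independent of them and proves Theorems C and D.

We write $g^h=h^{-1}gh$ and $[g,h]=g^{-1}g^h$. We say that $h$ *inverts* $g$ if $g^h=g^{-1}$. We freely use the normal form theorems for amalgams and HNN extensions [LS, Chapter IV].

## 2. Special presentations

Call a presentation *special* if it has the form

$$
\Pi=\big\langle\, e,x,b_1,b_2,\sigma_1,\dots,\sigma_k \;\big|\; e^3,\ [\sigma_j,e],\ [\sigma_j,x],\ [\sigma_j,e^{c_j}]\quad(1\le j\le k)\,\big\rangle,
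\tag{1}
$$

where the $c_j$ are arbitrary words in the generators. The element $e$ has order exactly 3 in $\Pi$, as the abelianization shows.

By the Novikov–Boone theorem there is a finitely presented group $\Gamma$ with unsolvable word problem. List the words in its generators effectively as $W_0,W_1,\dots$, and put
$$S=\{i : W_i=1\text{ in }\Gamma\}.$$
This set is not recursive.

**Proposition 2.1.** *There are a special presentation $\Pi$, a word $\tau$, and a computable sequence of words $w_i$ such that*

- *if $i\in S$, then $[\tau,w_i]=1$ in $\Pi$;*
- *if $i\notin S$, then $\tau$ and $\tau^{w_i}$ freely generate a free subgroup of rank two in $\Pi$.*

*Proof.* Let $G=\langle e,x\mid e^3\rangle$, and put $u=e^x$ and $f=e^u$. Each of the subgroups $D=\langle e,u\rangle$ and $H=\langle e,f\rangle\le D$ is a free product $\mathbb Z/3*\mathbb Z/3$. The subgroup
$$F=\langle u,u^e,u^{e^2}\rangle$$
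is normal in $D$ with cyclic quotient. Thus $H$ normalizes $F$, and $[H,H]\le F$.

*Step 1: a normal subgroup of $H$.* Every countable group embeds in a quotient of $\mathbb Z/3*\mathbb Z/3$ [LS, Theorem V.10.3]. Embed $\Gamma*\langle g\rangle$, with $g$ of infinite order, in a quotient $\bar H$ of $H$. Choose preimages in $H$ of its generators, and write $\hat W\in H$ for the resulting lift of a word $W$.

Let $R$ be the finite set of elements $f^j\hat r f^{-j}$, where $r$ is a defining relator of $\Gamma$ and $j=0,1,2$. Let $K$ be the normal closure in $H$ of $\{[e,\rho]:\rho\in R\}$. Put
$$w_i=[\hat W_i,\hat g^3]\in[H,H].$$
We claim that $w_i\in K$ if and only if $i\in S$.

In $H/K$, each $\hat r$ centralizes $\langle e,e^f,e^{f^2}\rangle$. This subgroup is normal and contains all cubes, so its centralizer is normal and commutes with $\hat g^3$. If $i\in S$, then $\hat W_i$ lies in this centralizer, so $w_i\in K$. If $i\notin S$, then $w_i$ is nontrivial in $\bar H$, whereas $K$ maps trivially to $\bar H$. This proves the claim.

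*Step 2: two HNN extensions.* Put
$$E_1=\langle G,s\mid [s,u],[s,u^e],[s,u^{e^2}]\rangle,\qquad M=\langle\, e,\ f^s,\ e^\rho\ (\rho\in R)\,\rangle\le E_1.$$
We claim that $M\cap[H,H]=K$.

The subgroup $M\cap F$ contains every $[e,\rho]$ and is normalized by $e$ and $f^s$. Since $s$ centralizes $F$, the elements $f^s$ and $f$ act in the same way on $F$. Hence $M\cap F$ is normalized by $H$ and contains $K$.

For the reverse inclusion, form the HNN extension of $D\times D$ whose stable letter conjugates $(e,e)$ to $(u,1)$. Map $E_1$ to it by sending $e$ to $(e,e)$, $x$ to the stable letter, and $s$ to $(1,u)$. Every $w\in F$ maps to $(w,1)$, and
$$f^s\mapsto(f,f),\qquad e^\rho\mapsto(e[e,\rho],e).$$
So $M$ maps into the subgroup $\{(h,h')\in H\times H: hK=h'K\}$. If $w\in M\cap[H,H]$, then $(w,1)$ lies in this subgroup, so $w\in K$. This proves the claim.

Let $E_2$ be the HNN extension of $E_1$ with a stable letter $\tau$ centralizing $M$. We have $w_i\in M$ if and only if $i\in S$. By Britton's lemma, both conclusions of the proposition hold in $E_2$. It remains to embed $E_2$ in a group with a special presentation.

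*Step 3: making the presentation special.* Apart from $e^3$, the relators of $E_2$ form two lists, one for $s$ and one for $\tau$. Each list has the form
$$[q,e_1],\dots,[q,e_n],$$
where $q$ is a generator, the $e_i$ are conjugates of $e$, and $e_1,\dots,e_{n-1}\in G$.

Let $E$ be the current group, and take such a list with $n\ge1$. Put $P=\langle e_1,\dots,e_{n-1}\rangle\le G$. The exponent sum in $q$ is a homomorphism $E\to\mathbb Z$ vanishing on $G$, so $\langle P,q\rangle=P\times\langle q\rangle$ with $q$ of infinite order. Take a copy $G'$ of $G$ and form
$$E*_{P\times\langle q\rangle}(G'\times\langle q\rangle).$$
Then adjoin a stable letter $q'$ conjugating $G$ to its copy $G'$. The resulting group contains $E$. It is obtained from $E$ by adding the generator $q'$ and the relators
$$[q,e^{q'}],\quad [q,x^{q'}],\quad [q',e_1],\dots,[q',e_{n-1}].$$

The old relators $[q,e_i]$ with $i<n$ are now redundant, because $e_i=e_i^{q'}\in G^{q'}$. Delete them, and repeat the construction with the shorter list belonging to $q'$. The process ends with a generator whose list is empty.

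Treat both $s$ and $\tau$ in this way, and call the two final generators $b_1,b_2$. Every other generator $q\ne e,x$ now has exactly three relators in its list. They say that $q$ commutes with $e^{q'}$, with $x^{q'}$, and with one further conjugate of $e$. The triangular change of generators $\sigma=q'q\,q'^{-1}$ makes the presentation special. ∎

## 3. Twist-spun torus knots

For odd $n\ge3$, write $\operatorname{alt}(g,h)=ghg\cdots g$ for the alternating product with $n$ letters. The torus knot $T(2,n)$ has a group generated by two meridians $\mu,\mu'$, with the relation $\operatorname{alt}(\mu,\mu')=\operatorname{alt}(\mu',\mu)$. By Zeeman [Ze], its $n$-twist spin is a smooth 2-knot with meridian $\mu$ and group
$$\Theta_n=\langle \mu,\mu'\mid \operatorname{alt}(\mu,\mu')=\operatorname{alt}(\mu',\mu),\ \mu^n\text{ is central}\rangle.$$
This 2-knot is fibred, and its fibre is the punctured $n$-fold cyclic branched cover of $T(2,n)$. In particular, the commutator subgroup of $\Theta_3$ is the quaternion group of order 8. So $\Theta_3$ contains an element of order two.

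In $\Theta_n$ put
$$v=\operatorname{alt}(\mu,\mu')\,\mu^{-n},\qquad \lambda=v^2.$$
Conjugation by $v$ interchanges $\mu$ and $\mu'$, so $\lambda$ is central.

Let $\Omega_n=\Theta_n/\langle\mu^n\rangle$, and write $\alpha,\alpha'$ for the images of $\mu,\mu'$. In $\Omega_n$ we have $v=\operatorname{alt}(\alpha,\alpha')$. Since this word is a palindrome, $\Omega_n$ has an involutory automorphism that inverts $\alpha$, $\alpha'$, $v$ and $\lambda$.

**Lemma 3.1.** *For odd $n\ge5$, the element $\alpha\in\Omega_n$ has order $n$, and $\lambda\in\Omega_n$ has infinite order.*

*Proof.* The abelianization of $\Omega_n$ is $\mathbb Z/n$, generated by $\alpha$. Its commutator subgroup is the fundamental group of the $n$-fold cyclic branched cover $\Sigma$ of $T(2,n)$. The Seifert fibration of $S^3$ having $T(2,n)$ as a regular fibre lifts to $\Sigma$, and $\lambda=(\alpha\alpha')^n$ is the class of a regular fibre; see [Mil].

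The quotient $\Omega_n/\langle\lambda\rangle$ is the $(2,n,n)$ triangle group, which is infinite. Hence $\pi_1(\Sigma)$ is infinite. In a Seifert fibred 3-manifold with infinite fundamental group, a regular fibre has infinite order [Sc, Lemma 3.2]. ∎

**Lemma 3.2.** *Let $n$ be an odd prime.*

*(a) Suppose that $\mu$ has finite squarefree order in some quotient of $\Theta_n$. In this quotient write $\mu=\alpha\zeta$, where $\alpha\in\langle\mu\rangle$, $\alpha^n=1$ and $\zeta\in\langle\mu^n\rangle$. Put $\alpha'=\mu'\zeta^{-1}$. Then $v=\operatorname{alt}(\alpha,\alpha')$, and conjugation by $v$ interchanges $\alpha$ and $\alpha'$.*

*(b) Conversely, take a homomorphism $\Omega_n\to E$ and an element $\zeta\in E$ centralizing its image. Then $\mu\mapsto\alpha\zeta$, $\mu'\mapsto\alpha'\zeta$ defines a homomorphism $\Theta_n\to E$ that sends $v$ to $\operatorname{alt}(\alpha,\alpha')$.*

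*Proof.* In both cases $\zeta$ commutes with $\alpha$ and $\alpha'$. Therefore $\operatorname{alt}(\alpha\zeta,\alpha'\zeta)=\operatorname{alt}(\alpha,\alpha')\zeta^n$ and $(\alpha\zeta)^n=\zeta^n$. Both statements follow. ∎

**Lemma 3.3.** *Let $E$ be a group, let $\sigma\in E$, and let $C$ be the centralizer of $\sigma$ in $E$. For odd $n\ge5$, there are a group $E'\supset E$ and a homomorphism $\Omega_n\to E'$ with the following properties.*

1. *The image of $\lambda$ is $\sigma$.*
2. *The image of $\alpha$ has order $n$ and centralizes $E$.*
3. *The image of $\Omega_n$ centralizes $C$, and together they generate the central product $(C\times\Omega_n)/\langle(\sigma,\lambda^{-1})\rangle$.*

*Proof.* By Lemma 3.1, $C\times\langle\alpha\rangle$ embeds in this central product. Amalgamate the central product with $E\times\langle\alpha\rangle$ along $C\times\langle\alpha\rangle$. ∎

## 4. Building 2-knots by surgery

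For a smooth 2-knot $K\subset S^4$, let $M(K)$ be the closed manifold obtained by replacing a neighbourhood $S^2\times D^2$ of $K$ with $D^3\times S^1$. Its fundamental group is the knot group, and its *core circle* $\{0\}\times S^1$ represents a meridian.

The core circle has two framings. Surgery with one of them gives back $S^4$, and surgery with the other gives the Gluck twist of $K$. Call $K$ *admissible* if both surgeries give the standard smooth $S^4$. Every twist-spun knot is admissible, by a theorem of Gordon [Go1]; see also [Pa]. This includes the unknot.

We use three standard facts about circles in 4-manifolds. Removing a circle does not change the fundamental group. Surgery on a circle kills the normal closure of its class. Homotopic embeddings of a disjoint union of circles are ambient isotopic.

**Lemma 4.1.** *Let $K_1,\dots,K_r$ be admissible 2-knots with groups $G_j$ and meridians $\mu_j$. For $2\le j\le r$, let $Z_j\in G_1*\dots*G_r$ lie in the normal closure of $\mu_1,\dots,\mu_{j-1}$. Then*
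$$\langle\, G_1*\dots*G_r\mid \mu_j=Z_j\quad(2\le j\le r)\,\rangle$$
*is the group of an admissible 2-knot with meridian $\mu_1$.*

*Proof.* In $M(K_1)\#\cdots\#M(K_r)$, choose disjoint circles $\gamma_1,\dots,\gamma_r$ representing $\mu_1,\ \mu_2Z_2^{-1},\dots,\ \mu_rZ_r^{-1}$. We claim that surgery on all these circles, with any framings, gives $S^4$.

After an ambient isotopy, $\gamma_1$ is the core circle of $M(K_1)$. Surgery on it gives $M(K_2)\#\cdots\#M(K_r)$. In this manifold $\gamma_2$ represents $\mu_2$. For $j>2$, the image of $Z_j$ lies in the normal closure of $\mu_2,\dots,\mu_{j-1}$. The claim follows by induction on $r$.

Let $K\subset S^4$ be the 2-sphere created by the surgery on $\gamma_1$. Then $M(K)$ is the result of surgery on $\gamma_2,\dots,\gamma_r$ alone, and its core circle is $\gamma_1$. So $K$ has the stated group and meridian. It is admissible by the claim. ∎

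## 5. Encoding a special presentation in a 2-knot group

This section contains the main construction.

**Proposition 5.1.** *Let $\Pi$ have the special presentation (1), and let $\Phi$ be the free group on its generators. There are an admissible 2-knot, with group $\pi$ and meridian $\nu$, and a homomorphism $\theta:\Phi\to\pi$ such that for every $\xi\in\Phi$:*

*(i) if $\xi=1$ in $\Pi$, then $\theta(\xi)$ commutes with $\theta(\Phi)$;*

*(ii) if $\xi$ has infinite order in $\Pi$, then $\nu$ and $\theta(\xi)$ freely generate a free group of rank two.*

### 5.1. The construction

Take the index sets
$$J_1=\{0,1,\dots,k\},\qquad J_2=\{x,b_1,b_2\},\qquad J=J_1\sqcup J_2.$$
Choose distinct primes $n_j\ge5$ for $j\in J$, and put $N=3\prod_{j\in J}n_j$. Write $\mu_j,v_j,\lambda_j$ for the elements $\mu,v,\lambda$ of $\Theta_{n_j}$. Let $A$ be a copy of $\Theta_3$, with meridian $\nu$, and choose $a\in A$ of order two. Let $\langle h\rangle\cong\mathbb Z$ be the group of the unknot.

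In the free product of $A$, $\langle h\rangle$ and all the $\Theta_{n_j}$, put
$$t=a\,a^h,\qquad y=t^{N/(3n_x)}.$$
The exponent $N/(3n_x)$ is odd; write it as $2\ell+1$. Define $\theta$ by
$$\theta(e)=t^{N/3},\qquad \theta(x)=\lambda_x,\qquad \theta(b_i)=\lambda_{b_i},\qquad \theta(\sigma_j)=\lambda_j.$$
For $1\le j\le k$ put
$$g_j=\theta(c_j)\,v_x,\qquad m_j=g_jv_jg_j^{-1},$$
and let $m=m_1m_2\cdots m_k$. Define $\pi$ to be the quotient of the free product by the relations

$$
\mu_j=t\quad(j\in J_1),\qquad \mu_j=t^3\quad(j\in J_2),\qquad h=m\,v_0\,m^{-1}\,t^{-\ell}.
\tag{2}
$$

Order the factors with $A$ first, then the $\Theta_{n_j}$, and $\langle h\rangle$ last. Every knot group is normally generated by its meridian. So $t$ lies in the normal closure of $\nu$, and the right side of the last relation lies in the normal closure of $\nu$ and the $\mu_j$. By Lemma 4.1, $\pi$ is the group of an admissible 2-knot with meridian $\nu$.

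### 5.2. Proof of (i)

Since $a$ and $a^h$ both square to 1, we have $a^h=at$, and $a$ inverts $t$.

Let $V\le\pi$ be generated by the images of the $\Theta_{n_j}$. It contains $t$ and $\theta(\Phi)$. The element $t^N$ is a power of $\mu_j^{n_j}$ for every $j$, so it is central in $V$. It is inverted by $a$, so $\langle t^N\rangle$ is normal in $\langle V,a\rangle$.

We work in $\langle V,a\rangle/\langle t^N\rangle$ and show that $\theta$ kills all relators of $\Pi$ there. It follows that $\theta(\xi)\in\langle t^N\rangle$ whenever $\xi=1$ in $\Pi$, which gives (i). We abbreviate $\theta(e)$ and $\theta(c_j)$ to $e$ and $c_j$.

**Initial relations.** The order of $t$ now divides the squarefree number $N$. Define $\alpha_j,\alpha_j'$ from $\mu_j,\mu'_j$ as in Lemma 3.2(a). Then $\alpha_j$ generates the $n_j$-primary part of $\langle t\rangle$, and $e$ generates its 3-primary part. In particular $e^3=1$ and $\langle y\rangle=\langle e,\alpha_x\rangle$.

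Since $\mu_j^{n_j}$ is central in $\Theta_{n_j}$, we have the following.

- The image of $\Theta_{n_j}$ commutes with $\alpha_i$ whenever $i\ne j$.
- For $j\in J_1$ it also commutes with $e$, and hence with $y$.

Each $\lambda_j$ is central in $\Theta_{n_j}$, so it commutes with *every* $\alpha_i$. Therefore $\theta(\Phi)$ commutes with every $\alpha_i$. It follows that each $g_j$ commutes with $\alpha_0,\dots,\alpha_k$, and that $m$ commutes with $\alpha_0$.

We also have $\langle y^{g_j}\rangle=\langle e^{c_jv_x},\alpha_x'\rangle$ and $v_x\in\langle\alpha_x,\alpha_x'\rangle$. Hence

$$
\langle y,\ y^{g_j}\rangle=\langle e,\ e^{c_j},\ \alpha_x,\ \alpha_x'\rangle.
\tag{3}
$$

**Step 1: $y^m=\lambda_0$.** The last relation in (2) gives
$$a^{mv_0m^{-1}}=a^{ht^\ell}=(at)^{t^\ell}=at^{2\ell+1}=ay.$$
Put $a_1=a^m$ and $a_2=(ay)^m$, so that $a_2=a_1^{v_0}$.

Both $a$ and $ay$ invert $\alpha_0$, and $m$ commutes with $\alpha_0$. Thus $a_1$ and $a_2$ both invert $\alpha_0$. Conjugating the statement for $a_2$ by $v_0^{-1}$ shows that $a_1$ also inverts $\alpha_0'$. So $a_1$ inverts the palindrome $v_0=\operatorname{alt}(\alpha_0,\alpha_0')$. Therefore $a_2=v_0^{-1}a_1v_0=a_1v_0^2$, and
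$$y^m=a_1a_2=\lambda_0.$$
In particular, $y^m$ commutes with $\alpha_1,\dots,\alpha_k$.

**Step 2: $v_j$ commutes with $y^{g_j}$ for $1\le j\le k$.** This is equivalent to saying that $m_j$ commutes with $y$. Suppose inductively that $m_1,\dots,m_{j-1}$ commute with $y$. Then
$$y^m=\big(y^{g_jv_j}\big)^{g_j^{-1}m_{j+1}\cdots m_k}.$$
The element $\alpha_j$ commutes with the left side by Step 1. It also commutes with $g_j^{-1}m_{j+1}\cdots m_k$, by the initial relations. Hence it commutes with $y^{g_jv_j}$. Conjugating by $v_j^{-1}$, we see that $y^{g_j}$ commutes with $\alpha_j'$.

The element $y^{g_j}$ also commutes with $\alpha_j$, because $y$ and $g_j$ do. So it commutes with $v_j=\operatorname{alt}(\alpha_j,\alpha_j')$. This completes the induction.

**Conclusion.** For $1\le j\le k$, the element $\theta(\sigma_j)=v_j^2$ commutes with $y$ and with $y^{g_j}$. By (3) it commutes with $e$, with $e^{c_j}$, and with $\theta(x)=v_x^2$. Together with $e^3=1$, these are the relations of $\Pi$. This proves (i).

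### 5.3. Proof of (ii)

We construct a group containing $\Pi$ in which the relations (2) can be solved.

First consider an abstract cyclic group $\langle t\rangle$ of order $N$, with elements $e$, $\alpha_j$ and $y$ defined as above. It is the direct product of $\langle e\rangle$ and the $\langle\alpha_j\rangle$. Fix an expression for $y$ as a product of powers of $e$ and $\alpha_x$.

**Adjoining the knot groups.** Start with $\Pi$ and apply Lemma 3.3 once for each index, in the order
$$j=x,\ b_1,\ b_2,\ 1,\dots,k,\ 0.$$
At the step $j$ take $n=n_j$, and take the element $\sigma$ of that lemma to be, respectively,
$$x,\ b_1,\ b_2,\ \sigma_1,\dots,\sigma_k,\ y.$$
Here $y$ is given by its expression in $e\in\Pi$ and the element $\alpha_x$ adjoined at the first step. Call the final group $E$, and write $\Omega(j)=\langle\alpha_j,\alpha_j'\rangle$ for the image of $\Omega_{n_j}$.

Each $\alpha_j$ centralizes everything constructed before it. So $e$ and the $\alpha_j$ commute and have distinct prime orders. They generate a copy of the cyclic group $\langle t\rangle$, which defines $t\in E$.

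We claim that $\Omega(j)$ commutes with $\alpha_i$ for $i\ne j$. If $i$ comes after $j$, this is Lemma 3.3(2). If $i$ comes before $j$, then $\alpha_i$ commutes with the chosen value of $\lambda_j$, so Lemma 3.3(3) applies. For $j\in J_1$, the element $e$ also commutes with the chosen value of $\lambda_j$, and hence with $\Omega(j)$.

By Lemma 3.2(b), we obtain homomorphisms $\Theta_{n_j}\to E$ that send $\mu_j$ to $t$ for $j\in J_1$ and to $t^3$ for $j\in J_2$. They send $v_j$ to $\operatorname{alt}(\alpha_j,\alpha_j')$ and $\lambda_j$ to its chosen value. Define $g_j,m_j,m\in E$ by the formulas of §5.1, with $\theta(c_j)$ read as $c_j\in\Pi$.

**The element $m$ commutes with $v_0$.** Since $\sigma_j$ commutes with $x$, it commutes with $\Omega(x)$ by Lemma 3.3(3). It also commutes with $e$ and $e^{c_j}$. Identity (3) holds in $E$ by the same computation as before, so $\sigma_j$ commutes with $y^{g_j}$.

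The element $y^{g_j}$ is present before the step $j$. By Lemma 3.3(3), it commutes with $v_j$. Hence every $m_j$ commutes with $y$, and so does $m$. Applying Lemma 3.3(3) at the last step shows that $m$ commutes with $v_0$.

**Adjoining $a$ and $h$.** Put $T=\langle e,\alpha_j\ (j\ne0)\rangle$. By Lemma 3.3(3),
$$L:=\langle t,\Omega(0)\rangle\cong(T\times\Omega_{n_0})/\langle(y,\lambda^{-1})\rangle.$$
Inversion on $T$, together with the automorphism of $\Omega_{n_0}$ inverting $\alpha$ and $\alpha'$, inverts $(y,\lambda^{-1})$. It therefore induces an involutory automorphism of $L$ that inverts $t$ and $v_0$. Let $a$ act on $L$ by this automorphism, and form
$$E^+=E*_L(L\rtimes\langle a\mid a^2\rangle).$$
Put $h=v_0t^{-\ell}\in E^+$. Since $a^{v_0}=av_0^2=ay$, we get $a^h=(ay)^{t^{-\ell}}=at$. Thus $a\,a^h=t$. Since $m$ commutes with $v_0$, we also have $h=mv_0m^{-1}t^{-\ell}$.

All relations (2) now hold, so we have a homomorphism
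$$\pi\longrightarrow A*_{\langle a\rangle}E^+.$$
Its composite with $\theta$ is the natural map $\Phi\to\Pi\subset E^+$.

Suppose that $\xi$ has infinite order in $\Pi$. The meridian $\nu$ has infinite order in $A$. So no nonzero power of either element lies in the finite amalgamated subgroup $\langle a\rangle$. By the normal form theorem, they freely generate a free group. Hence so do $\nu$ and $\theta(\xi)$ in $\pi$. This proves (ii) and Proposition 5.1. ∎

## 6. Proofs of Theorems A and B

Apply Proposition 5.1 to the presentation of Proposition 2.1. Let $K$ be the resulting admissible 2-knot, and put
$$\omega_i=\theta\big([[\tau,w_i],\tau]\big)\in\pi.$$
If $i\in S$, then $\omega_i=1$ by (i). If $i\notin S$, then $[[\tau,w_i],\tau]$ is a nontrivial element of the free group $\langle\tau,\tau^{w_i}\rangle\le\Pi$. In that case $\nu$ and $\omega_i$ freely generate a free group of rank two, by (ii).

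**Proof of Theorem B.** Words for the $\omega_i$ are computable, and $\omega_i=1$ exactly when $i\in S$. So $\pi$ has unsolvable word problem. By [GGS, §7], if some $n$-knot group has unsolvable word problem, then no algorithm decides whether a locally flat PL $n$-sphere in $S^{n+2}$ is unknotted. ∎

**Proof of Theorem A.** Let $M=M(K)\#M(K)$, with fundamental group $\pi*\pi'$, where primes denote the second copy. Let $X_i$ be obtained by surgery, with any framings, on two disjoint circles representing
$$\nu\,(\omega_i')^{-1}\qquad\text{and}\qquad \nu'\,\omega_i^{-1}.$$
The element $\omega_i$ is a commutator, so $H_1(X_i)=0$. Since $\chi(M)=-2$, we have $\chi(X_i)=2$. By Poincaré duality, $X_i$ is an integral homology sphere.

If $i\in S$, the two circles are homotopic, and hence isotopic, to the two core circles. Since $K$ is admissible, $X_i$ is diffeomorphic to $S^4\#S^4=S^4$.

If $i\notin S$, then $\pi_1(X_i)$ is the amalgam of $\pi$ and $\pi'$ along the free subgroups $\langle\nu,\omega_i\rangle$ and $\langle\omega_i',\nu'\rangle$. It is therefore infinite.

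To compute a triangulation of $X_i$, fix a PL triangulation of $M$. Fix also edge loops representing $\nu$ and the images under $\theta$ of the generators of $\Phi$, in both copies. These are finite data independent of $i$. Given $i$, write down the two required edge loops. Search through subdivisions and combinatorial homotopies until they are represented by disjoint simple closed edge paths. Since $M$ is orientable, their second derived neighbourhoods are PL copies of $S^1\times D^3$. Find explicit PL identifications by another search through subdivisions, and replace both neighbourhoods by $D^2\times S^2$. Both searches terminate, because the objects sought exist.

Finally, let $Y$ be any closed connected smooth 4-manifold. If $i\in S$, then $Y\#X_i$ is diffeomorphic to $Y$. If $i\notin S$, Grushko's theorem shows that $\pi_1(Y)*\pi_1(X_i)$ has larger rank than $\pi_1(Y)$, so $Y\#X_i$ is not homotopy equivalent to $Y$. An algorithm recognizing $Y$, for any of the stated equivalences, would decide $S$. ∎

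**Corollary 6.1.** *No algorithm decides whether a finite 5-dimensional simplicial complex is a PL manifold, or whether it is a topological manifold.*

*Proof.* If $i\in S$, the suspension of $X_i$ is a PL 5-sphere. Otherwise its suspension points have non-simply-connected links, so it is not a topological manifold. ∎

## 7. Two-relator groups and balanced presentations

Notation in this section is independent of the preceding sections.

Call a sequence $u_1,\dots,u_k$ in a group $G$ *tight* if each $u_i$ lies in the normal closure of
$$u_1,\dots,u_{i-1}\qquad\text{and}\qquad [u_i,g]\quad(g\in G).$$
Thus, in any quotient of $G$ where the earlier terms vanish and $u_i$ is central, $u_i$ vanishes too. Every homomorphism sends tight sequences to tight sequences.

### 7.1. One relator can carry a tight sequence

For $p\ge2$ and $q=p+1$, put
$$B=\langle s,t\mid s^{-1}t^ps=t^q\rangle,\qquad \Delta=\langle x,y\mid x^q=y^p\rangle.$$
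In $B$ let $t_j=t^{s^j}$, so that $t_j^q=t_{j+1}^p$. For $u\in\Delta$, let $u^{(j)}\in B$ be its image under $x\mapsto t_j$, $y\mapsto t_{j+1}$.

**Lemma 7.1.** *Let $u_1,\dots,u_k$ be tight in $\Delta$, let $v\in\Delta$, and put*
$$U(v)=u_1^{(-k)}u_2^{(-k+1)}\cdots u_k^{(-1)}\;v^{(0)}\;u_k^{(1)}\cdots u_2^{(k-1)}u_1^{(k)}.$$
*In any quotient of $B$ in which $U(v)$ commutes with $s$, all the elements $u_i^{(j)}$ are trivial. In particular, $U(v)=v^{(0)}$ in that quotient.*

*Proof.* Write $U=U(v)$ and $D_{i,j}=\langle t_i,\dots,t_j\rangle$. The element

$$
t_i^{\,q^{j-i}}=t_j^{\,p^{j-i}}
\tag{4}
$$

is a power of every generator of $D_{i,j}$, so it is central in $D_{i,j}$.

We have $U\in D_{-k,k+1}$, and $U$ commutes with $s$. Conjugating (4) by powers of $s$ shows that $U$ commutes with both $t^{q^{2k+1}}$ and $t^{p^{2k+1}}$. These exponents are coprime, so $U$ commutes with $t$. Thus $U$ is central.

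Suppose that all shifts of $u_1,\dots,u_{i-1}$ vanish, and put $n=k-i+1$. Then
$$U=u_i^{(-n)}\,Y\,u_i^{(n)},\qquad Y\in D_{-n+1,n}.$$

By (4), $u_i^{(-n)}$ commutes with $t_{-n+1}^p$. It is also the product of the central element $U$ and an element of $D_{-n+1,n+1}$, so it commutes with $t_{-n+1}^{q^{2n}}$. Hence it commutes with $t_{-n+1}$. After shifting, $u_i^{(0)}$ commutes with $t_1$.

Likewise, $u_i^{(n)}$ commutes with $t_n^q$. It is the product of $U$ and an element of $D_{-n,n}$, so it commutes with $t_n^{p^{2n}}$. Hence $u_i^{(0)}$ commutes with $t_0$.

Thus $u_i^{(0)}$ is central in $\langle t_0,t_1\rangle$. By tightness it is trivial, and so are its shifts. ∎

### 7.2. Encoding relations in a tight sequence

**Lemma 7.2.** *Let $F$ be free on $f_1,\dots,f_n$, and let $N$ be the normal closure of a finite set $R\subset F$. For some $p$, there are a homomorphism $\iota:F\to\Delta$ and a tight sequence $u_1,\dots,u_k$ in $\Delta$, contained in $[\Delta,\Delta]$, such that $\bar\Delta=\Delta/\langle\!\langle u_1,\dots,u_k\rangle\!\rangle$ has the following properties.*

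*(a) The image of $[[N,F],F]$ in $\bar\Delta$ is trivial.*

*(b) Let $\phi:F\to E$ be a homomorphism killing $N$, and let $Z\le E$ be central. Suppose that each $\phi(f_i)$ has infinite order modulo $Z$. Then there are a group $E^+\supset E$, in which $Z$ is central, and a homomorphism $\psi:\bar\Delta\to E^+$ with $\psi\iota=\phi$.*

*Proof.* Put $\ell_0=2$ and choose distinct odd primes $\ell_1,\dots,\ell_{2n}$. Let
$$W=\langle a_0,\dots,a_{2n}\mid a_i^{\ell_i}\rangle,\qquad \tau=a_0,\qquad L=\langle a_1,\dots,a_{2n}\rangle.$$
Map $F$ to $L$ by $f_i\mapsto a_{2i-1}a_{2i}$. Consider the sequence in $W$ consisting first of the elements
$$[a_i,a_j^\tau]\qquad(1\le i,j\le2n),$$
and then of the elements
$$[a_i^r\,a_i^\tau,\ \tau]\qquad(1\le i\le 2n,\ r\in R).$$

*The sequence is tight.* If $[g,h]$ is central, then $[g,h]^d=[g^d,h]=[g,h^d]$. So a central commutator of elements of coprime orders is trivial. This handles $[a_i,a_j^\tau]$ for $i\ne j$.

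If $[a_i,a_i^\tau]$ is central, then it has odd order and is inverted by $\tau$, so it is trivial.

Once the first family vanishes, $L$ commutes with $L^\tau$. Then $a_i^ra_i^\tau$ has odd order, and the coprime-order argument handles the second family.

*Its consequences.* Modulo the whole sequence, we have $a_i^ra_i^\tau=a_i(a_i^r)^\tau$. Thus $[a_i,r]$ lies in the image of $L^\tau$, so it is central in the image of $L$. Hence $R$, and therefore $N$, maps into the second centre of the image of $L$. So $[[N,F],F]$ maps trivially.

*Transfer to $\Delta$.* Put $p=\ell_0\ell_1\cdots\ell_{2n}$ and
$$\Lambda=\Delta/\langle x^q\rangle=\langle x,y\mid x^q,y^p\rangle.$$
Let $y_i=y^{p/\ell_i}$, and map $W$ to $\Lambda$ by $a_i\mapsto x^iy_ix^{-i}$.

The central element $x^q$ has infinite order in the abelianization of $\Delta$. So $[\Delta,\Delta]\to[\Lambda,\Lambda]$ is an isomorphism, and it respects conjugation. Use it to lift the image of our sequence to $[\Delta,\Delta]$. The lifted sequence is tight, since all the normal closures in the definition of tightness lie in $[\Delta,\Delta]$.

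Let $\iota$ be any lift of $F\to W\to\Lambda$. Since $\iota([[N,F],F])\le[\Delta,\Delta]$, statement (a) follows from the corresponding statement in $W$.

*Proof of (b).* For each $i$ in turn, amalgamate $E$ with $(\mathbb Z/\ell_{2i-1}*\mathbb Z/\ell_{2i})\times Z$ along $\mathbb Z\times Z$, identifying $\phi(f_i)$ with $a_{2i-1}a_{2i}$. This extends $\phi$ to a homomorphism $L\to E_1$, where $E_1\supset E$ and $Z$ is central in $E_1$.

For a group $G$ with central subgroup $Z$, let $G\wr_Z d$ be the quotient of the wreath product $G\wr\mathbb Z/d$ by
$$\{(z_1,\dots,z_d)\in Z^d: z_1\cdots z_d=1\}.$$
It contains $G$ as the first coordinate, and $Z$ is central in it. The cyclic shift $c$ has order $d$, and the subgroups $G^{c^i}$, for $0\le i<d$, commute pairwise.

Extend $\phi$ to $W\to E_2=E_1\wr_Z2$ by sending $\tau$ to the shift. This kills both families, because $\phi(r)=1$ for $r\in R$.

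Finally put $E^+=E_2\wr_Zq$, with shift $c$. Define $\Lambda\to E^+$ by
$$x\mapsto c,\qquad y_i\mapsto\phi(a_i)^{c^i}.$$
This is well defined: $\langle y\rangle$ is the direct product of the $\langle y_i\rangle$, and their images commute because $2n<q$. Its composite with $W\to\Lambda$ is $\phi$. It therefore induces the required map $\psi$. ∎

### 7.3. Proof of Theorem D

By Higman [Hi] and Baumslag, Dyer and Miller [BDM], there is a finitely presented acyclic group $G$ containing every finitely presented group. Choose a finite presentation $F/N$ of $G\times\mathbb Z$ in which every generator has nonzero $\mathbb Z$-coordinate. Apply Lemma 7.2, and use part (b) with $E=G\times\mathbb Z$ and $Z=1$.

The image of $F$ in $\bar\Delta$ maps onto $G\times\mathbb Z$ under $\psi$. The kernel is the image of $N$, which lies in the second centre by (a). So the image of $F$ is obtained from $G\times\mathbb Z$ by two successive central extensions. Every central extension of an acyclic group splits. Hence $G$ lifts through both extensions and embeds in $\bar\Delta$.

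By Lemma 7.1, imposing $U(1)=1$ on $B$ is equivalent to imposing $u_1^{(0)}=\dots=u_k^{(0)}=1$. Therefore
$$\langle s,t\mid s^{-1}t^ps=t^{p+1},\ U(1)=1\rangle\ \cong\ \langle\bar\Delta,s\mid x^s=y\rangle.$$
The elements $x$ and $y$ have infinite order in $\bar\Delta$, because the $u_i$ lie in $[\Delta,\Delta]$. So the right side is an HNN extension of $\bar\Delta$, and it contains $G$. ∎

### 7.4. Proof of Theorem C

Take a finitely presented group $\Gamma$ with unsolvable word problem. Replacing it by $\Gamma\times\mathbb Z$, we may assume that its generators have infinite order. Let $F$ be free on these generators and two more letters $g,h$. Apply Lemma 7.2 with $R$ the set of relators of $\Gamma$.

For a word $w$ in the generators of $\Gamma$, put $v_w=\iota([[w,g],h])$. Consider the balanced presentation
$$P_w=\big\langle\, a,b,t\ \big|\ aba=bab,\quad s^{-1}t^ps=t^{p+1},\quad a=U(v_w)\,\big\rangle,$$
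where $s$ abbreviates $(ab)^3$. It is computable from $w$. We show that it presents the trivial group exactly when $w=1$ in $\Gamma$.

**Suppose that $w=1$ in $\Gamma$.** The first relation implies that $s$ commutes with $a$, and hence with $U(v_w)$. By Lemma 7.1, all the $u_i^{(0)}$ vanish and $a=v_w^{(0)}$. By Lemma 7.2(a), $a=1$. The first relation now gives $b=1$, so $s=1$. The second gives $t=1$.

**Suppose that $w\ne1$ in $\Gamma$.** Let $\mathcal H$ be the Heisenberg group with generators $g_\gamma,h_\gamma$, for $\gamma\in\Gamma$, and a central generator $\zeta$ of infinite order. Here $[g_\gamma,h_\gamma]=\zeta$, and all other pairs of generators commute. Form $E=\mathcal H\rtimes\Gamma$, with $g_\gamma^\delta=g_{\gamma\delta}$ and $h_\gamma^\delta=h_{\gamma\delta}$.

Define $\phi:F\to E$ by the natural map on the generators of $\Gamma$, together with $g\mapsto g_1$ and $h\mapsto h_1$. Then
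$$\phi([[w,g],h])=[g_w^{-1}g_1,h_1]=\zeta.$$
Apply Lemma 7.2(b) with $Z=\langle\zeta\rangle$. Combining $\psi$ with the abelianization $\bar\Delta\to\mathbb Z$ gives a homomorphism $\bar\Delta\to E^+\times\mathbb Z$. It sends $v_w$ to the central element $\zeta=(\zeta,0)$.

Let $X,Y$ be the images of $x,y$. Their $\mathbb Z$-coordinates are nonzero, so $(X,\zeta)$ and $(Y,\zeta)$ are each a basis of a free abelian subgroup of rank two. Form the HNN extension
$$Q=\langle E^+\times\mathbb Z,\ s\mid X^s=Y,\ \zeta^s=\zeta\rangle.$$
The homomorphism $B\to Q$ given by $s\mapsto s$ and $t\mapsto X$ sends $U(v_w)$ to $\zeta$. Moreover $\langle\zeta,s\rangle\cong\mathbb Z^2$.

In the trefoil group $\langle a,b\mid aba=bab\rangle$, the elements $a$ and $(ab)^3$ also generate $\mathbb Z^2$. Amalgamate this group with $Q$ by identifying $a$ with $\zeta$ and $(ab)^3$ with $s$. All three relations of $P_w$ hold in the amalgam, and $a$ has infinite order there. So $P_w$ presents an infinite group.

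This proves the first assertion of Theorem C. The presentation complex of $P_w$ has Euler characteristic 1, so it is contractible exactly when it is simply connected. It can be triangulated effectively, which proves the second assertion. ∎
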